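\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{fact}[theorem]{Fact}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\SL}{\mathsf{SL}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\lk}{lk}

\title{On the third homology of thin subgroups of $\mathsf{SL}_3(\mathbb{Z})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\frenchspacing

\begin{abstract}
We prove that a subgroup of $\SL_3(\Z)$ with nonzero third real homology contains a lattice in a minimal horospherical subgroup of $\SL_3(\R)$. Combined with a theorem of Oh, this shows that the third real homology of every thin subgroup of $\SL_3(\Z)$ vanishes, so that top-degree homology detects finite index among Zariski-dense subgroups. The same holds with coefficients in any isometric Banach module. As consequences, the $3$-dimensional Poincar\'e duality groups in $\SL_3(\Z)$ are virtually lattices in Nil or Sol, and no closed aspherical $3$-manifold group embeds, even coarsely, in a finitely generated thin subgroup.
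\end{abstract}

\maketitle

\section{Introduction}

The starting point of this paper is a question of M. Kapovich.

\begin{question}\label{q} \textup{(}\cite[Q.~1.1]{Dur}\textup{)}
Which finitely generated torsion-free groups occur as subgroups of $\SL_3(\Z)$?
\end{question}

The difficulty lies with the \emph{thin} subgroups, those that are Zariski-dense and of infinite index. Free groups and surface groups occur as thin subgroups \cite{LRT}. Kapovich asks whether $\Z^2*\Z$ does, and Reid asks the same of finite-volume hyperbolic $3$-manifold groups \cite{Dur,KDK,LR}. The virtual cohomological dimension of $\SL_3(\Z)$ is $3$. We leave Question~\ref{q} open, but we prove the following restriction on all thin subgroups, finitely generated or not.

\begin{theorem}\label{thin}
If $H$ is a thin subgroup of $\SL_3(\Z)$, then $H_3(H;\R)=0$.
\end{theorem}

This resembles Strebel's theorem \cite{St} on infinite-index subgroups of Poincar\'e duality groups, but it has no such formal explanation. The corresponding statement for $\SL_2(\Z)$ and $H_1$ is false, and $\SL_3(\Z)$ itself contains lattices in Nil and Sol. Each of these lattices contains a lattice in a \emph{minimal horospherical} subgroup of $\SL_3(\R)$, that is, in the unipotent radical of the stabilizer of a point or a line of $\PP(\R^3)$. Douba and Tsouvalas \cite{DT} showed that lattices in minimal horospherical subgroups are exactly the \emph{regular} $\Z^2$ subgroups of $\SL_3(\R)$, and we use their name for them. Our main result says that a $3$-cycle always forces a regular $\Z^2$.

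\begin{theorem}\label{main}
Let $H<\SL_3(\Z)$, and let $V$ be a real Banach space on which $H$ acts by linear isometries. If $H_3(H;V)\neq0$, then $H$ contains a regular $\Z^2$.
\end{theorem}

By results of Oh \cite{Oh98,Oh99} (see \cite[\S1]{DT}), a Zariski-dense subgroup of $\SL_3(\Z)$ containing a regular $\Z^2$ has finite index. So Theorem~\ref{thin} follows, with any coefficients $V$ as above. The level $3$ congruence subgroup has nonzero third real homology \cite{LS}, and by transfer so do its finite-index subgroups. This gives a criterion for finite index.

\begin{corollary}
A Zariski-dense subgroup of $\SL_3(\Z)$ has finite index if and only if one of its finite-index subgroups has nonzero third real homology.
\end{corollary}

We also obtain the following two statements. The second comes from the module $V=\ell^\infty(H)$.

\begin{corollary}\label{pd}
A $3$-dimensional Poincar\'e duality group contained in $\SL_3(\Z)$ is virtually a lattice in Nil or Sol.
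\end{corollary}

\begin{corollary}\label{coarse}
The fundamental group of a closed aspherical $3$-manifold admits no coarse embedding into a finitely generated thin subgroup of $\SL_3(\Z)$.
\end{corollary}

In particular, Reid's question has a negative answer for closed manifolds. By contrast, closed hyperbolic $3$-manifold groups do occur as thin subgroups of $\SL_4(\Z)$; see \cite{Lee}.

Restrictions of this kind were known under dynamical assumptions. Anosov subgroups of $\SL_3(\R)$ are virtually free or surface groups \cite{CT}, and relative Anosov subgroups are Gromov-hyperbolic \cite{DT}. For arbitrary discrete groups, bounds on homological dimension in terms of the critical exponent go back to Kapovich \cite{Ka}, and were obtained in higher rank by Connell, McReynolds and Wang \cite{CMW}. Their bound for Zariski-dense non-lattices in $\SL_3(\R)$ does not go below $3$.

Our proof also passes through the critical exponent
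\[
\delta=\delta(H)=\limsup_{T\to\infty}\frac1T\log\#\{h\in H:\ \|h\|\,\|h^{-1}\|\leq e^T\},
\]
which equals $2$ for lattices. Theorem~\ref{main} results from two incompatible estimates.

\begin{proposition}\label{lower}
A counterexample $H$ to Theorem~\ref{main} satisfies $\delta(H)>1$.
\end{proposition}

\begin{proposition}\label{upper}
A counterexample $H$ to Theorem~\ref{main} satisfies $\delta(H)\leq1$.
\end{proposition}

Both begin with the observation that a $3$-cycle has nonzero intersection with some rational flat. For Proposition~\ref{lower}, Stokes' theorem then produces many elements with two comparable singular values. If $\delta\leq1$, these yield a measure that is excluded by the theorem of Einsiedler, Katok and Lindenstrauss \cite{EKL}. A related use of measure rigidity appears in work of Fr\k{a}czyk and Lee \cite{FL}. For Proposition~\ref{upper}, we multiply elements of $H$ in such a way that the norm of the product drops, and find too many distinct products when $\delta>1$. This step relies on the dimension formula of Li, Pan and Xu \cite{LPX} and on Orponen's radial projection theorem \cite{Or}.

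The proof of Proposition~\ref{lower} uses the norm on $V$, and we do not know the answer to the following.

\begin{question}
Does every thin subgroup of $\SL_3(\Z)$ have virtual cohomological dimension at most $2$?
\end{question}

\section{Preliminaries}

Let $G=\SL_3(\R)$, $\Gamma=\SL_3(\Z)$, $K=\mathsf{SO}(3)$ and $X=G/K$, with base point $o$. Let $A$ be the positive diagonal subgroup. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ if also $b\lesssim a$. For $g\in G$ with singular values $\sigma_1\geq\sigma_2\geq\sigma_3$, set
\[
t_1(g)=\log\frac{\sigma_1}{\sigma_2}=\log\frac{\|g\|^2}{\|g^{-1}\|},\qquad t_2(g)=\log\frac{\sigma_2}{\sigma_3}=\log\frac{\|g^{-1}\|^2}{\|g\|}.
\]
Put $\mu=(t_1,t_2)$ and $\rho=t_1+t_2$, and let $\mu(go,g'o)=\mu(g^{-1}g')$. For $a\in\R^2$, let $e^a\in A$ be the matrix whose consecutive diagonal entries have ratios $e^{a_1},e^{a_2}$.

Points of $\PP(\R^3)$ are represented by column vectors and lines by row vectors. If $g=ke^{\mu(g)}k'$ with $k,k'\in K$, the \emph{attracting flag} of $g$ consists of the point $ke_1$ and the line $\varphi_g=e_3^*k^{-1}$. Thus $\|\varphi_gg\|=\sigma_3(g)$. The Weyl sector from $y\in X$ towards a flag $f$ is denoted by $\Sigma(y,f)$. Fix a small constant $\eps_0>0$.

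\begin{fact}\label{T}
Let $H<\Gamma$ have infinite index, and put $m(y)=\#\{h\in H: d(y,hy)\leq\eps_0\}$. For each $\eps>0$, uniformly in $y$ and $a$,
\[
\#\{h\in H:\ \|\mu(y,ho)-a\|\leq1\}\lesssim m(y)^{1/2}e^{(3/2+\eps)\rho(a)}.
\]
In particular, $\delta(H)\leq 3/2$.
\end{fact}

Indeed, matrix coefficients of $K$-invariant unit vectors in $L^2(H\backslash G)$ are $O(e^{-(1/2-\eps)\rho})$ by \cite{Oh02}. Apply this to the $H$-periodizations of the indicator functions of small balls about $o$ and $y$.

\begin{fact}\label{sch} \textup{(}\cite{AMS,Be}; see also \cite{Qu}\textup{)}
Let $H<G$ be discrete and Zariski-dense. There are a subsemigroup $H^+$, a finite set $\Phi$ with $H=\Phi H^+\Phi$, a flag $f^+$ and $C>0$ such that, for $u\in H^+$ and $v\in H^+\cup\{1\}$,
\begin{enumerate}
\item $\|\mu(uv)-\mu(u)-\mu(v)\|\leq C$;
\item $uo$ is within $C$ of the point of $\Sigma(o,uvf^+)$ with coordinate $\mu(u)$.
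\end{enumerate}
\end{fact}

To construct $H^+$, fix a loxodromic element of $H$, and take the semigroup generated by all $h$ with large $t_1,t_2$ such that the attracting flags of $h$ and $h^{-1}$ are close to its attracting and repelling fixed flags. The inverses and the transposes of the elements of $H^+$ then form semigroups with the same properties. An infinite product $u_1u_2\cdots$ has a \emph{limit flag} $\lim u_1\cdots u_nf^+$, which may replace $uvf^+$ in (2) for any prefix $u$.

By (2), the product $uv$ and the approximate value of $\mu(u)$ determine $u$ up to boundedly many possibilities. Counting $k$-fold products and letting $k\to\infty$ therefore gives, for each $R$,
\begin{equation}\label{sharp}
\#\{h\in H:\ \|\mu(h)-a\|\leq R\}\lesssim e^{\delta\rho(a)}.
\end{equation}

\begin{lemma}\label{LA}
Let $\varphi$ be a unit row vector and $E\geq2$. Suppose that $\|\varphi g\|\leq E\sigma_3(g)$, $\|\varphi g'\|\leq E\sigma_3(g')$ and $\|\mu(g)-\mu(g')\|\leq\log E$. Then $\rho(g^{-1}g')\leq2t_1(g)+O(\log E)$.
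\end{lemma}

\begin{proof}
We may assume $\varphi=e_3^*$. Write $g=\diag(M,\|\varphi g\|)\,nk$, with $M$ a $2\times2$ block, $n$ unipotent and $k\in K$. Comparison with $\|g^{-1}\|$ gives $\|n^{\pm1}\|\lesssim E$. So the singular values of $M$ are $\sigma_1(g),\sigma_2(g)$ up to factors $E^{O(1)}$. Decompose $g'$ in the same way and multiply.
\end{proof}

\emph{Until the end of Section~\ref{sup}, the group $H$ is a counterexample to Theorem~\ref{main}.} By transfer we may assume that $H$ lies in the level $3$ congruence subgroup $\Gamma(3)$. Note that $H$ has infinite index, and that the transposed group $H^T$ is a counterexample too. Each triangle in $\PP(\R^3)$ determines a maximal flat in $X$, called \emph{rational} if the vertices are rational.

\begin{lemma}\label{form}
There are $R_0>0$ and a bounded closed real $2$-form $\eta$ on $X$, supported in the interior of the $R_0$-neighborhood of $Ho$, with nonzero integral over some rational flat.
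\end{lemma}

\begin{proof}
By Poincar\'e duality, $H_3(H;V)=H^2_c(H\backslash X;V)=H_c^2(\Gamma(3)\backslash X;W)$, where $W$ is the module induced from $V$. Let $\overline X$ be the Borel--Serre bordification. The homology of $(\overline X,\partial\overline X)$ is concentrated in degree $2$, where it is the Steinberg module $\mathrm{St}$, and $\mathrm{St}$ is generated by the rational flats \cite{BS,AR}. Hence $H_3(H;V)\cong\mathrm{Hom}_{\Gamma(3)}(\mathrm{St},W)$, the isomorphism being integration over rational flats. Represent a nonzero class by an equivariant $V$-valued form with compact support modulo $H$, and compose with a suitable bounded linear functional.
\end{proof}

We constantly use the following observation: if $go$ is within bounded distance of $\Gamma o$, then
\begin{equation}\label{int}
\|g^{-1}v\|\gtrsim1\quad\text{and}\quad\|\varphi g\|\gtrsim1\quad\text{for all nonzero integral }v,\varphi.
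\end{equation}

Call a flag $f$ \emph{escaping} if $\Sigma(o,f)$ meets each bounded neighborhood of $Ho$ in a bounded set. By \eqref{int}, a flag whose point or line is rational is escaping. For escaping flags put
\[
e(p,q)=\int_{\Sigma(o,(p,pq))}\eta-\int_{\Sigma(o,(q,pq))}\eta,\qquad \lk(p_1,p_2,p_3)=e(p_1,p_2)+e(p_2,p_3)+e(p_3,p_1),
\]
where sectors are oriented by the coordinates $(t_1,t_2)$. Up to sign, $\lk$ is the integral of $\eta$ over the flat of the triangle, and it vanishes on collinear triples. Provided all the flags involved are escaping, $\lk$ of a triangle is the sum of its values on the three triangles obtained by replacing one vertex with a given point. The same holds for replacing one side with a given line.

For a point $x$ and a line $\ell\not\ni x$, let $Y(x,\ell)\cong\R\times\mathbb H^2$ be the union of the flats of the triangles $(x,p_1,p_2)$ with $p_i\in\ell$. Each such flat cuts $Y(x,\ell)$ into two halves, one for each of the arcs into which $p_1,p_2$ cut $\ell$.

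\begin{lemma}\label{chain}
Suppose that the flags of the triangle $(x,p_1,p_2)$ are escaping and that $\lk(x,p_1,p_2)\neq0$. Let $F$ be its flat and $Y^+$ either half. Then there is a \emph{chain} in $Y^+$: an infinite sequence of distinct $h_i\in H$ with $d(h_0o,F)\leq R_0$, $d(h_io,Y^+)\leq R_0$ and $d(h_io,h_{i+1}o)\leq2R_0$.
\end{lemma}

\begin{proof}
Intersect $Y^+$ with the closed $R_0$-neighborhood of $Ho$, and let $Z$ be the union of the finitely many components that meet $F$. If $Z$ were compact, then $\mathbf 1_Z\eta$ would be a closed form with compact support on $Y^+$, and Stokes' theorem would give $\int_F\eta=0$. So $Z$ is unbounded, and K\"onig's lemma provides the chain.
\end{proof}

\begin{lemma}\label{zd}
The group $H$ contains no transvections and is Zariski-dense. A subgroup of $H$ that is not Zariski-dense has $O(T^2)$ elements with $\|h^{\pm1}\|\leq T$.
\end{lemma}

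\begin{proof}
Suppose $\tau=1+x\varphi\in H$ is a transvection. Replacing a vertex of a rational triangle having $\lk\neq0$ by $x$, we find a rational line $\ell\not\ni x$ and a chain in $Y(x,\ell)$. Along it $\|h_i^{-1}x\|\,\|\ell h_i\|$ is bounded. By integrality, some $h\in H\smallsetminus\{1\}$ fixes both $x$ and $\ell$. If $h$ moves the line $\varphi$, then $\tau$ and $h\tau h^{-1}$ generate a regular $\Z^2$. Otherwise $h$ is a transvection with axis $\varphi$ and center $\varphi\cap\ell\neq x$, and $\tau,h$ generate a regular $\Z^2$. Both cases are excluded.

A proper connected $\mathbb Q$-subgroup of $\SL_3$ fixes a rational point or line, or is a torus, or is a form of $\mathsf{SO}_3$. As there are no transvections, a subgroup of $H$ that fixes a rational point or line embeds in $\mathsf{GL}_2(\Z)$ through the Levi quotient. In all three cases we get the stated count, and virtual cohomological dimension at most $2$. The latter rules out $H$ itself.
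\end{proof}

\section{Proof of Proposition \ref{lower}}

\noindent\emph{Claim 1. Let $y\in X$ and $D=\min_{h\in H}\rho(\mu(y,ho))$. Choose a flag $f$ according to the probability measure invariant under the stabilizer of $y$. For each $R$, the expected number of points of $Ho$ within $R$ of $\Sigma(y,f)$ is $O(e^{-D/7})$. In particular, almost every flag is escaping.}

\begin{proof}[Proof of Claim 1]
The sector passes within $R$ of $ho$ with probability $O(e^{-2\rho(\mu(y,ho))})$. By Fact~\ref{T}, it suffices to show that $m(y)\lesssim e^{2D/3}$.

For small $\eps_0$, the elements counted by $m(y)$ are unipotent, since their characteristic polynomials are integral and $\Gamma(3)$ is neat. By the Margulis lemma they generate a unipotent group. This group contains no transvections, so it is trivial or generated by a regular unipotent $u$. If $d(y,u^ny)\leq\eps_0$, then $\rho(v^n)\leq2D+O(1)$ for a conjugate $v\in H$ of $u$ that depends only on $y$. On the other hand, $v^n+v^{-n}-2=n^2(v-1)^2$, and $(v-1)^2$ is a nonzero integral matrix. Hence $\rho(v^n)\geq3\log|n|-O(1)$, and $|n|\lesssim e^{2D/3}$.
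\end{proof}

\noindent\emph{Claim 2. The function $\lk$ is nonzero on a set of triples of positive measure.}

\begin{proof}[Proof of Claim 2]
Let $F$ be a rational flat with $\int_F\eta\neq0$. On a circle of large radius $D$ in $F$, choose points $y_0,\dots,y_n=y_0$ at consecutive distances at most $1$, with $n=O(D)$. At each $y_i$, one of the six integral vectors and covectors defining $F$ has exponentially small length, so $d(y_i,Ho)\gtrsim D$.

Choose points $v_i\in\PP(\R^3)$ independently, each uniformly as seen from $y_i$, with $v_n=v_0$. Seen from $y_i$, the flags $(v_i,v_iv_{i+1})$ and $(v_{i+1},v_iv_{i+1})$ have bounded densities. By Claim 1, with positive probability all these flags are escaping, and the sectors from $y_i$ towards them stay at distance more than $R_0+1$ from $Ho$.

Form the locally finite cycle consisting of the polygon $y_0\cdots y_n$ in $F$, these $2n$ sectors, and the strips between the rays from $y_i$ and from $y_{i+1}$ to $v_{i+1}$. Only the polygon meets the support of $\eta$. Sliding the tips of the sectors to $o$ is a homotopy that stays within bounded distance of the sectors, and so it preserves the integral of $\eta$. Therefore $\sum_ie(v_i,v_{i+1})=\pm\int_F\eta\neq0$. This sum equals $\sum_i\lk(v,v_i,v_{i+1})$ for almost every $v$.
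\end{proof}

\noindent\emph{Claim 3. For some $C$, the number $N_S$ of $h\in H$ with $|t_1(h)+2t_2(h)-S|\leq C$ satisfies $N_S\gtrsim e^S$ for all large $S$.}

\begin{proof}[Proof of Claim 3]
For $p\in\mathbb S^2$, let $y_S(p)$ be the point with coordinate $(S,0)$ on the ray from $o$ to $p$. For a line $\ell$, let $\Delta_S(\ell)$ be the union over $p\in\ell$ of the segments $\{t_1+2t_2=S\}$ of the sectors $\Sigma(o,(p,\ell))$. This is a disc in a hyperbolic plane, bounded by $y_S(\ell)$. Let $n_S(\ell)$ be the number of orbit points within $R_0$ of it. Only the elements counted by $N_S$ contribute, each for a set of lines of measure $O(\sigma_3(h)^3)=O(e^{-S})$. Thus
\begin{equation}\label{caps}
\int n_S(\ell)\,d\ell\lesssim e^{-S}N_S.
\end{equation}

By Claims 1 and 2, there is a smooth function $\Psi$ on $(\mathbb S^2)^3$, supported near a basis of $\R^3$, with $\int\Psi\lk\neq0$. Let $\lk_S$ be defined like $\lk$, using sectors truncated at $t_1+2t_2=S$. By Claim 1, $\lk_S\to\lk$ in $L^1$. Let $T$ be the spherical triangle with vertices $p_1,p_2,p_3$ and sides $\ell_j$. The six truncated sectors, three sectors of the discs $\Delta_S(\ell_j)$, and $y_S(T)$ together form a cycle. Hence
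\[
\lk_S(p_1,p_2,p_3)=\pm\int_Ty_S^*\eta+O\Big(\sum_jn_S(\ell_j)\Big).
\]
The integral of the first term against $\Psi$ is $\int_{\mathbb S^2}\chi\,y_S^*\eta$, for a smooth function $\chi$ independent of $S$. Since $y_S$ is even and the antipodal map reverses orientation, we may take $\chi$ odd.

The hemispherical transform is a bijection on smooth odd functions \cite{Ru}. So $\chi(p)=\int\kappa(\ell)\operatorname{sign}(\ell p)\,d\ell$ with $\kappa$ bounded. By Stokes' theorem, the integral of $y_S^*\eta$ over a hemisphere bounded by $\ell$ is $\pm2\int_{\Delta_S(\ell)}\eta=O(n_S(\ell))$. Using \eqref{caps} we conclude that $|\int\Psi\lk_S|\lesssim e^{-S}N_S$.
\end{proof}

\begin{proof}[Completing the proof of Proposition \ref{lower}]
Suppose $\delta\leq1$. By \eqref{sharp}, the elements with $t_2>R$ contribute $O(e^{S-R})$ to $N_S$. So, for a fixed $R$ and all large $S$, there are $\gtrsim e^S$ elements with $\mu(h)$ within $R$ of $(S,0)$. Their inverses have $\mu$ near $(0,S)$. By Fact~\ref{sch}, for every $b$ with large coordinates there are $\gtrsim e^{\rho(b)}$ elements of $H^+$ with $\mu$ at bounded distance from $b$.

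Let $\mathcal S_n$ be the set of $h\in H^+$ with $\mu(h)$ within a large fixed distance of $(3n,3n)$, so that $\#\mathcal S_n\asymp e^{6n}$. For $h\in\mathcal S_n$, choose $k_h\in K$ sending the standard flag to $hf^+$. Let $\lambda_n$ be the law of $Hk_he^b\in H\backslash G$, with $h$ uniform in $\mathcal S_n$ and $b$ uniform in $[n,2n]^2$. For each $b$, a definite proportion of the $h\in\mathcal S_n$ factor as $uv$ with $u,v\in H^+$ and $\mu(u)$ near $b$. For these $h$, the point $Hk_he^b$ lies in a fixed compact set. Hence a vague limit $\lambda$ of the $\lambda_n$ is a nonzero finite $A$-invariant measure.

Let $a=e^{(1,1)}$, let $\Omega\subset G$ be open and bounded, and for $h'\in H$ put
\[
E(j,h')=\{Hg:\ g\in\Omega,\ ga^j\in h'\Omega\}.
\]
If $Hk_he^b\in E(j,h')$, then $h=h_1h'h_2$ with $\mu(h_1)$ near $b$ and $\mu(h_2)$ near $(3n-j,3n-j)-b$. So \eqref{sharp} gives $\lambda(E(j,h'))\lesssim e^{-2j}$, uniformly in $j$ and $h'$.

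It follows that the projection $\bar\lambda$ of $\lambda$ to $\Gamma\backslash G$ has positive entropy for $a$. Indeed, suppose not. Partition $\Gamma\backslash G$ into one set of measure less than $\eps^2$ and finitely many bounded pieces of very small diameter. By the Shannon--McMillan--Breiman theorem, most orbit segments of length $j$ have one of $e^{\eps j}$ itineraries and spend at most $\eps j$ steps in the first set. An itinerary determines the homotopy class of the segment, up to $e^{O(s)}$ possibilities for each visit of duration $s$ to the first set. So, for suitable $\Omega$ and large $j$, half the mass of $\lambda$ is covered by $e^{O(\eps j)}$ sets $E(j,h')$. This is absurd for small $\eps$.

By \cite[Thm.~1.3, Cor.~1.4]{EKL}, an $A$-ergodic probability measure on $\Gamma\backslash G$ of positive entropy is the Haar measure. So $\bar\lambda$, and therefore $\lambda$, has a nonzero absolutely continuous part. The square root of its density is an $A$-invariant vector in $L^2(H\backslash G)$. By the Howe--Moore theorem $H$ is a lattice, a contradiction.
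\end{proof}

\section{Proof of Proposition \ref{upper}}\label{sup}

Fix a rational triangle with $\lk\neq0$. Translating $\eta$, we may replace it by any $H$-translate. Call a flag $(p,\ell)$ \emph{admissible} if $\ell$ misses the vertices and $p$ misses the sides. For each vertex $x$, the line $\ell$ and the two sides through $x$ form a triangle. Let $F_x$ be its flat, and let $Y_x^+$ be the half of $Y(x,\ell)$ whose arc does not contain $p$. If $h\in H$ and $ho$ is within bounded distance of $Y_x^+$, then
\begin{equation}\label{coord}
h=g\diag(y_1,y_2,y_3)\,k,\qquad 0<y_1\leq y_2,\quad y_1y_2y_3=1.
\end{equation}
Here the columns of $g$ represent $p$, a point $\xi$ of that arc, and $x$. The matrices $g^{\pm1}$ and $k^{\pm1}$ are bounded, locally uniformly in the flag.

Apply \eqref{int} to $x$, to $\ell$ and to the two sides. We get $y_3\lesssim1$ always, $y_3$ bounded below in terms of $\ell$ if $\ell$ is rational, and $y_1\gtrsim1$ if $ho$ is near $F_x$.

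\begin{lemma}\label{cross}
Let $(p,\ell)$ be admissible.
\begin{enumerate}
\item For some vertex $x$, infinitely many points of $Ho$ lie within bounded distance of $Y_x^+$. Along them $y_2/y_3\to\infty$.
\item If $\ell$ is rational, then some $Y^+_x$ contains a chain. Along it $y_2/y_3\to\infty$ and $y_1/y_3\to0$, and these ratios change by bounded factors at each step.
\end{enumerate}
\end{lemma}

\begin{proof}
If one of the flags of the three new triangles is not escaping, then infinitely many orbit points lie near some $F_x$. Otherwise, and in particular if $\ell$ is rational, one of the three triangles has $\lk\neq0$ and Lemma~\ref{chain} applies. The limits follow from the bounds on $y_3$.
\end{proof}

Let $\cR$ be the closure of $\R\cdot H$ in the space of $3\times3$ matrices. It is a semigroup. The proof of the next lemma uses a minimality argument close to that of Dey and Hurtado \cite{DH}. Its last step is of a kind familiar from semigroups of M\"obius maps \cite{JS}.

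\begin{lemma}\label{corner}
There is a decomposition $\R^3=z_0\oplus m_0$, with $\dim z_0=1$, such that the elements of $\cR$ with kernel $z_0$ and image $m_0$ induce a closed cocompact subgroup $S$ of $\mathsf{PGL}(m_0)$.
\end{lemma}

\begin{proof}
Let $\mathcal U\subset G$ be a small open set of matrices sending the standard flag to admissible flags.

\medskip\noindent\emph{Claim 1. There is a compact set $\mathcal K\subset\mathsf{GL}_3(\R)$ with the following property. If $E\in\mathcal U$ and $\gamma=E\diag(\lambda_1,\lambda_2,\lambda_3)E^{-1}\in H$ with $\lambda_1>\lambda_2>\lambda_3>0$, then either}
\begin{itemize}
\item[(I)] \emph{$E\diag(0,1,e^{-n})\,\mathcal K$ meets $\cR$ for all $n\geq0$, or}
\item[(II)] \emph{$\mathcal K\diag(1,0,e^{-n})E^{-1}$ meets $\cR$ for all $n\geq0$.}
\end{itemize}

\begin{proof}[Proof of Claim 1]
For each large $N$, choose a rational flag within $(\lambda_3/\lambda_1)^{2N}$ of the attracting fixed flag of $\gamma$, and a chain as in Lemma~\ref{cross}. For $h$ in the chain and $j\leq N$, formula \eqref{coord} gives
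\[
\gamma^{-j}h=E_j\diag(y_1\lambda_1^{-j},y_2\lambda_2^{-j},y_3\lambda_3^{-j})\,k,\qquad E_j=\gamma^{-j}g\diag(\lambda_1^j,\lambda_2^j,\lambda_3^j).
\]
As $j\to\infty$, we have $E_j=EB+o(1)$, with $B$ diagonal and $B^{\pm1}$ bounded independently of $\gamma$.

Suppose that, for infinitely many $N$, the chain starts with $y_2/y_3\leq(\lambda_2/\lambda_3)^N$. Then it contains an $h$ with $y_2/y_3\asymp e^n(\lambda_2/\lambda_3)^N$. Since $y_1\leq y_2$, a projective limit of the $\gamma^{-N}h$ is as in (I).

Otherwise the initial value of $y_2/y_3$ tends to infinity with $N$. At the start of the chain $(y_1/y_3)^2=y_1^3y_2/y_3\gtrsim y_2/y_3$, so the initial value of $y_1/y_3$ tends to infinity too. Choose $j\leq N$ tending to infinity so slowly that $(\lambda_1/\lambda_3)^j$ stays below this value. The chain then contains an $h$ with $y_1/y_3\asymp e^{-n}(\lambda_1/\lambda_3)^j$. A projective limit of the $h^{-1}\gamma^j$ is as in (II).
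\end{proof}

\noindent\emph{Claim 2. The group $H$ acts minimally on the flag manifold.}

\begin{proof}[Proof of Claim 2]
Let $\Lambda$ be the limit set, which is the unique minimal set of flags \cite{Be}. Apply Claim 1 to any loxodromic element, after translating the triangle. We obtain $B\in\cR$ of rank two, with kernel $z$ and image $m$, say.

Translate the triangle so that $z$ misses its sides. For a rational admissible flag, the attracting flags along the chain accumulate at a flag of $\Lambda$ whose point lies in the arc of $Y_x^+$. Passing to limits, all but finitely many lines through $z$ contain a point $q\neq z$ of some flag in $\Lambda$. Since flags whose line avoids $z$ are dense in $\Lambda$, we get $(Bq,m)\in\Lambda$. So $\Lambda$ contains all flags with line $m$.

By minimality, whenever $\Lambda$ contains a flag, it contains all flags with the same line. The same argument for $H^T$ gives this for points. Hence $\Lambda$ is everything.
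\end{proof}

By Claim 2 and \cite[Lem.~3.6]{Be}, the eigenbases of loxodromic elements of $H$ are dense in $\mathcal U$. Conditions (I) and (II) are closed in $E$, so one of them holds on an open set. Transposition turns (II) into (I), up to permuting the basis, and it preserves the conclusion of the lemma. We may thus assume that (I) holds for all $E$ in a nonempty open set $\mathcal U'$, which we may take invariant under $H$.

Choose $B_0\in\cR$ of rank two whose kernel $z_0$ and image $m_0$ are complementary. Then $S$ is a closed subsemigroup of $\mathsf{PGL}(m_0)$. Let $\psi\in m_0^*\smallsetminus\{0\}$. By Claim 2, there is $E\in\mathcal U'$ such that $\psi B_0E$ is proportional to $e_3^*$ and $z_0\not\subset E\langle e_2,e_3\rangle$. Let $B_n=E\diag(0,1,e^{-n})k_n\in\cR$ be given by (I). Along a subsequence the kernels of the $B_n$ converge, and we choose $h\in H$ such that $hm_0$ avoids their limit. Then $s_n=B_0B_nhB_0|_{m_0}$ satisfies
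\[
|\det s_n|\asymp e^{-n},\qquad\|\psi s_n\|\lesssim e^{-n}.
\]
So, with determinants normalized to $\pm1$, every covector on $m_0$ can be made arbitrarily short by an element of $S$.

By compactness, each $g\in\mathsf{PGL}(m_0)$ of large norm admits $s\in S$ with $\|gs\|\leq\|g\|/2$. Hence every set $gS$ meets a fixed compact set. Given $s\in S$, choose $s_1,s_2,\ldots\in S$ such that all the products $ss_1ss_2\cdots ss_k$ lie in this compact set. Comparing two nearby products shows that $1$ is in the closure of $sS$, so $s^{-1}\in S$. Thus $S$ is a group, and it is cocompact.
\end{proof}

\begin{lemma}\label{steer}
\begin{enumerate}
\item There is $C_0$ such that every $g\in H$ admits $k,k'\in H$ with $\rho(k),\rho(k')\leq C_0t_1(g)$ and $t_1(gk),t_1(k'g)\leq C_0$.
\item Let $m$ be a line and $z$ a point. Let $\nu_1,\nu_2$ be nonzero measures with bounded densities on $m$ and on $\PP(\R^3/z)$. Let $\mathcal C$ be a compact set of pairs $(B_1,B_2)$ of rank-two matrices with $\operatorname{im}B_1=m$ and $\ker B_2=z$. There are $c>0$ and a finite subset of $H$ that contains, for each $(B_1,B_2)\in\mathcal C$, an element $k$ with $\sigma_2(B_1kB_2)\geq c$ and
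\[
(\nu_1\times\nu_2)\{(\theta,\theta'):\ d(\theta,B_1kB_2\theta')\leq r\}\geq cr\qquad(0<r<c).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $\varphi,\varphi'$ be orthonormal row vectors, and choose $h\in H$ such that $hm_0$ avoids their common kernel. By Lemma~\ref{corner}, some $B\in\cR$ with image $hm_0$ satisfies $\|\varphi B\|^2<10^{-2}\|\varphi B\wedge\varphi'B\|$. So does some $k\in H$, and by compactness finitely many $k$ suffice for all pairs. If $\varphi,\varphi'$ are the top two right singular vectors of $g$, then
\[
e^{t_1(gk)}=\frac{\|gk\|^2}{\|\wedge^2(gk)\|}\leq e^{t_1(g)}\frac{(\|\varphi k\|+e^{-t_1(g)}\|k\|)^2}{\|\varphi k\wedge\varphi'k\|}.
\]
So $t_1(gk)\leq t_1(g)-1$ when $t_1(g)$ is large, and we iterate. For $k'$, transpose.

(2) For a projective isomorphism $M\colon\PP(\R^3/z)\to m$, let $I(M)$ be the integral of the product of the densities of $\nu_1$ and $M_*\nu_2$. This is continuous in $M$. The measure in the statement, divided by $2r$, tends to $I(B_1kB_2)$, locally uniformly in the induced map. By compactness it is enough to find, for each pair, a $k$ such that $B_1kB_2$ has rank two and $I>0$.

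Choose $h,h'\in H$ such that $B_1h$ is injective on $m_0$ and $z_0\not\subset\operatorname{im}h'B_2$. A cocompact subgroup of $\mathsf{PGL}_2(\R)$ is ergodic on the circle, by the Lebesgue density theorem. So $I(B_1hBh'B_2)>0$ for some $B\in\cR$ with kernel $z_0$ and image $m_0$. Approximate $hBh'$ projectively by $k\in H$.
\end{proof}

\emph{From now on suppose that $\delta>1$.} Fix a small $\eps>0$. The constants in $O(\eps)$ will depend only on $H$. The constants in $\lesssim$ may depend on all our choices, but not on the word length $n$.

There are arbitrarily large $a$ such that at least $e^{(\delta-\eps/2)\rho(a)}$ elements have $\mu$ near $a$. Multiply these elements by their inverses, using Fact~\ref{sch}. For some $t$ much larger than $1/\eps$, we obtain a set $\cA\subset H^+$ with
\[
\mu(u)=(t,t)+O(1)\quad(u\in\cA),\qquad\log\#\cA=2(\delta-\eps)t+O(1).
\]
We may choose the points $uo$ far apart, and likewise the points $u^{-1}o$. By Fact~\ref{sch}(2), the set $\cA$ then generates a free semigroup, and an infinite word is determined by its limit flag. By Lemma~\ref{zd}, the group generated by $\cA$ is Zariski-dense. All of this applies equally to $\cA^{-1}$, $\cA^T$ and $(\cA^{-1})^T$.

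We give words the uniform Bernoulli measure. For a unit row vector $\varphi$, set
\[
\mathcal N_n(\varphi)=\{u\in\cA^n:\ \|\varphi u\|\leq e^{\eps tn}\sigma_3(u)\}.
\]
The first step in the proof of the next lemma adapts an idea of Hochman and Rapaport \cite{HR} for planar self-affine measures.

\begin{lemma}\label{dim}
Let $(p,\ell)$ be the limit flag of a random infinite word in $\cA$.
\begin{enumerate}
\item Each of $p$ and $\ell$ determines the word almost surely, and their laws are exact-dimensional of dimension greater than $3/2$.
\item There are sets $\mathcal T_n\subset\cA^n$, whose complements have exponentially small probability, such that $\#(\mathcal T_n\cap\mathcal N_n(\varphi))\leq e^{O(\eps tn)}$ for all $\varphi$ and all large $n$.
\end{enumerate}
The same holds for $\cA^{-1}$.
\end{lemma}

\begin{proof}
(1) By duality it suffices to treat $p$. Let $\nu$ be its law, and let $\check\nu$ be the corresponding law for $\cA^{-1}$. Let $\chi_1=t+O(1)$ and $\chi_2=2t+O(1)$ be the differences between the top Lyapunov exponent and the other two. Let $h_F\leq\log\#\cA$ be the Furstenberg entropy of $\nu$, that is, the mutual information of $p$ and the first letter.

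Our walk is finitely supported, Zariski-dense and discrete, with entropy $\log\#\cA>\chi_1$. By \cite[\S1.2]{LPX}, together with the exact dimensionality proved in \cite{Ra,LL}, the following hold:
\begin{itemize}
\item for $\check\nu$-almost every $z$, the projection of $\nu$ from $z$ has exact dimension $1$;
\item $\nu$ has exact dimension $D=\min\{h_F/\chi_1,\ 1+(h_F-\chi_1)/\chi_2\}$.
\end{itemize}
As $\delta\leq3/2$, we have $\log\#\cA<\chi_1+\chi_2$, and so $D<2$.

We show that $\ell$ is almost surely a function of $p$. Let $k\to\infty$, put $r=e^{-k\chi_1}$, and let $u_k$ be the prefix of length $k$. Here $o(1)$ stands for a sequence tending to $0$ sufficiently slowly. Given a set $B$ of points, call a word \emph{$B$-rich} if the rectangle of size $r^{1-o(1)}\times r^{3/2}$ along $\ell$, centered at $p$, contains $r^{-1/2+o(1)}$ points of $B$ that are $r^{3/2}$-separated.

The probability that $p\in B$ and the word is not $B$-rich tends to $0$, uniformly in $B$. To see this, note that the law of $p$ given $u_k$ is $u_k\nu$, which with high probability is supported in the rectangle. The preimage under $u_k$ of the $r^{3/2}$-ball about $p$ meets the support of $\nu$ in a set that projects, from the attracting point of $u_k^{-1}$, into an arc of length $r^{1/2-o(1)}$. That point is within $r^{2/3}$ of a $\check\nu$-distributed point independent of $u_k^{-1}p$. So with high probability the ball has $u_k\nu$-measure at most $r^{1/2-o(1)}$. Let $B'\subset B$ be the set of points with this last property. The probability that $p\in B'$ while $u_k\nu(B')<1/k$ is at most $1/k$, and the assertion follows.

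Suppose that $\ell$ is not a function of $p$. Then there are $c>0$ and a set $B_0$ with $\nu(B_0)>0$ such that, for $p\in B_0$, the conditional law of $\ell$ gives mass at most $1-c$ to each arc of directions of length $c$. Shrinking $B_0$, we may assume that $\nu(B(p,s))=s^{D+o(1)}$ uniformly on $B_0$ as $s\to0$. Let $B_1$ be the set of $p\in B_0$ for which the word is $B_0$-rich with conditional probability greater than $1-c$. Then $\nu(B_1)\to\nu(B_0)$, so there is a $B_1$-rich word with $p\in B_1$.

At each of the $r^{-1/2+o(1)}$ resulting points of $B_1$, choose a $B_0$-rich rectangle making an angle at least $c/3$ with the first one. Two such rectangles with centers $jr^{3/2}$ apart share at most $r^{-1/2-o(1)}/j$ squares of a grid of side $r^{3/2}$. By Cauchy--Schwarz, as in C\'ordoba's argument \cite{Co}, their union contains $r^{-1+o(1)}$ points of $B_0$ that are $r^{3/2}$-separated. All of them lie within $r^{1-o(1)}$ of $p$. Hence $r^{D-o(1)}\geq r^{-1+3D/2+o(1)}$, which gives $D\geq2$, a contradiction.

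Thus $p$ determines the limit flag, and hence the word. So $h_F=\log\#\cA$ and $D=\delta-\eps+\frac12+O(1/t)>\frac32$.

(2) By (1), there are disjoint compact sets of lines $Q_a$, for $a\in\cA$, such that $\ell\in Q_{a_1}$ with probability greater than $1-\eps$, where $a_1$ is the first letter. Choose $k$ so that the first $k$ letters determine $\ell$ up to an error much smaller than the distances between these sets. Call a position $i$ of $u=a_1\cdots a_n$ \emph{good} if $a_{i+1}\cdots a_{i+k}$ begins an infinite word whose limit line lies in $Q_{a_{i+1}}$. Let $\mathcal T_n$ consist of the words with at most $2\eps n$ bad positions. Goodness depends on $k$ consecutive letters, so the complement of $\mathcal T_n$ has exponentially small probability.

Let $u\in\mathcal N_n(\varphi)$, and let $\varphi_i$ be the normalization of $\varphi a_1\cdots a_i$. By Fact~\ref{sch}(1), we have $\|\varphi_ia_{i+1}\cdots a_n\|\lesssim e^{\eps tn}\sigma_3(a_{i+1}\cdots a_n)$. For $i\leq(1-3\eps)n$, the line $\varphi_i$ is therefore exponentially close to the attracting line of $a_{i+1}\cdots a_n$. If $i$ is also good, then $Q_{a_{i+1}}$ is the set nearest to $\varphi_i$. So a word of $\mathcal T_n\cap\mathcal N_n(\varphi)$ is determined by its bad positions and $O(\eps n)$ letters. This leaves $2^n(\#\cA)^{O(\eps n)}=e^{O(\eps tn)}$ possibilities.
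\end{proof}

We now consider the growth of $H$ along a wall of the Weyl chamber:
\[
\alpha=\lim_{\theta\to0}\ \limsup_{T\to\infty}\frac1T\log\#\{h\in H:\ t_1(h)\leq\theta\,t_2(h),\ t_2(h)\leq T\}.
\]
Clearly $\alpha\leq\delta$.

\begin{lemma}\label{wall}
We have $\alpha\geq2\delta/3$.
\end{lemma}

\begin{proof}
Almost every infinite word in $\cA$ has an admissible limit flag, since stationary measures give no mass to proper subvarieties. Fix such a word, with prefixes $u_n$, and let $h$ be one of the elements from Lemma~\ref{cross}(1). In this paragraph and the next, constants may depend on the word. With $g$ as in \eqref{coord}, Fact~\ref{sch}(2) gives
\[
u_i=g\diag(\sigma_1(u_i),\sigma_2(u_i),\sigma_3(u_i))\,k_i
\]
with $k_i^{\pm1}$ bounded. Choose $n$ with $\sigma_2(u_n)/\sigma_3(u_n)\asymp y_2/y_3$, and let $w=u_n^{-1}h$. Up to bounded factors on both sides, $w$ is diagonal with entries $y_i/\sigma_i(u_n)$. The last two are comparable and the first is much smaller. Using $y_1\leq y_2$ and $y_3\lesssim1$, we find
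\[
t_1(w)=O(1),\qquad(1-O(\eps))tn\leq t_2(w)\leq(3+O(\eps))tn.
\]

Let $v=u_{n-j}^{-1}u_n$ be the suffix of $u_n$ of length $j=\min\{n,\lfloor t_2(w)/3t\rfloor\}$, and put $\varphi=e_1^*k_n$. Then $\|\varphi v^{-1}\|\lesssim\sigma_3(v^{-1})$ and $\|\varphi w\|\lesssim\sigma_3(w)$. The second bound shows that $\varphi_w$ is within $O(e^{-t_2(w)})$ of $\varphi$. Since $\rho(v)\leq t_2(w)$, it follows that $\|\varphi_wv^{-1}\|\lesssim\sigma_3(v^{-1})$.

So almost surely the following happens for infinitely many $n$: there are $j\in[n/4,n]$ and $w\in H$ with $t_1(w)\leq\sqrt n$ and $tn/2\leq t_2(w)\leq(3+O(\eps))tj$, such that the inverse of the suffix of $u_n$ of length $j$ lies in $\mathcal N_j(\varphi_w)$. Here $\mathcal N_j$ refers to $\cA^{-1}$. By the Borel--Cantelli lemma, for infinitely many $n$ this event has probability at least $n^{-3}$ for a single value of $j$. By Lemma~\ref{dim}(2), the number of elements $w$ involved is then at least $(\#\cA)^je^{-O(\eps tj)}$. Hence $\alpha\geq2\delta/3-O(\eps)$, and $\eps$ is arbitrary.
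\end{proof}

\begin{proof}[Completing the proof of Proposition \ref{upper}]
We construct many products $u^-wu^+$, with $u^\pm\in\cA^n$, in which the norm drops by a factor of about $r:=e^{-tn}$.

\medskip\noindent\emph{The middle factor.} By Fact~\ref{sch}, there are $s$ much larger than $1/\eps$ and a set $\cB\subset H^+$ generating a free semigroup, with $\#\cB\geq e^{(\alpha-\eps)s}$, whose elements have $t_1=O(\eps s)$ and $t_2=s+O(1)$. Take independent random sequences $(b_i)$ and $(b_i')$ in $\cB$. Let $m$ be the limit line of $b_1b_2\cdots$, and let $z$ be the limit point of $b_1'^{-1}b_2'^{-1}\cdots$.

By Lemma~\ref{LA} and discreteness, at most $e^{O(\eps sj)}$ words of length $j$ have their attracting line in a given ball of radius $e^{-(1-O(\eps))sj}$. The same holds for the transposes. Since $\alpha>2/3$, the laws of $m$ and $z$ give no mass to sets of Hausdorff dimension at most $1/2$.

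Let $j=\lceil(1+C_1\eps)tn/s\rceil$, with $C_1$ a large constant depending only on $H$. By Lemma~\ref{steer}(1), we can form
\[
w_1=b_1\cdots b_j\,k_1,\qquad w_2=k_2\,b_j'\cdots b_1',\qquad\rho(k_i)=O(\eps tn),
\]
with $t_1(w_i)\leq C_0$. Then $t_2(w_i)=(1+O(\eps))tn$. For $C_1$ large, $w_i/\|w_i\|=B_i+O(r)$, where $B_i$ has rank two, $\sigma_2(B_i)\gtrsim1$, $\operatorname{im}B_1=m$ and $\ker B_2=z$.

\medskip\noindent\emph{The outer factors.} Take independent random sequences $(a_i)$ and $(a_i')$ in $\cA$, and put $u^+=a_1\cdots a_n$ and $u^-=a_n'\cdots a_1'$. Let $(p^+,\ell^+)$ and $(p^-,\ell^-)$ be the limit flags of $a_1a_2\cdots$ and $a_1'^{-1}a_2'^{-1}\cdots$.

Orponen \cite{Or} proved that a compactly supported planar measure of finite $3/2$-energy has absolutely continuous projection from every center off its support, outside a set of centers of dimension at most $1/2$. Apply this, using Lemma~\ref{dim}(1), to pieces of the law of $p^+$ and, dually, of $\ell^-$. For almost every $(m,z)$ we can then restrict $(a_i)$ and $(a_i')$ to events of positive probability on which
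\begin{itemize}
\item the points $\ell^-\cap m$ and $p^+\bmod z$ have laws with bounded densities;
\item the distances $d(z,\ell^+)$ and $d(p^-,m)$ are bounded below.
\end{itemize}
Let $k$ be given by Lemma~\ref{steer}(2) for these two laws, and set $w=w_1kw_2$. We keep only a set of pairs $(m,z)$ of positive measure on which all the constants are uniform. Then
\[
t_1(w)=O(1),\qquad t_2(w)=(2+O(\eps))tn.
\]
The attracting line of $w$ and the attracting point of $w^{-1}$ are within $O(r)$ of $m$ and $z$. By the count of words in a ball above, we obtain at least $e^{(2\alpha-O(\eps))tn}$ distinct elements $w$.

Fix one of them. With probability $\gtrsim r$, the point $B_1kB_2p^+$ is within $r$ of $\ell^-\cap m$. For each fixed $(a_i')$ this has probability $O(r)$, so we may also require $u^-\in\mathcal T_n$. We thus get $\gtrsim r(\#\cA)^{2n}$ pairs $(u^-,u^+)$. Altogether the number of triples $(u^-,w,u^+)$ is at least
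\[
e^{(4\delta-1+2\alpha-O(\eps))tn}.
\]

\medskip\noindent\emph{The products.} Let $g=u^-wu^+$ for such a triple. Up to errors $r^{1-O(\eps)}$, the normalizations of $u^-$ and $u^+$ are matrices of rank one, with kernel $\ell^-$ and image $p^+$ respectively. Hence
\[
\|g\|\lesssim r^{1-O(\eps)}\|u^-\|\,\|w\|\,\|u^+\|\leq e^{(5/3+O(\eps))tn}.
\]
The normalizations of $(u^+)^{-1}$, $w^{-1}$ and $(u^-)^{-1}$ are also close to matrices of rank one. The first has kernel $\ell^+$, the second has image $z$ and kernel $m$, and the third has image $p^-$. By the lower bounds on $d(z,\ell^+)$ and $d(p^-,m)$,
\begin{equation}\label{inv}
\|g^{-1}\|\asymp\|(u^+)^{-1}\|\,\|w^{-1}\|\,\|(u^-)^{-1}\|=e^{(10/3+O(\eps))tn}.
\end{equation}
So $t_1(g)=O(\eps tn)$ and $t_2(g)=(5+O(\eps))tn$.

It remains to see that $g$ nearly determines the triple. By \eqref{inv},
\[
\|\varphi_gu^-\|\lesssim\sigma_3(u^-),\qquad\|\varphi_gu^-w\|\lesssim\sigma_3(u^-)\sigma_3(w).
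\]
The first bound and Lemma~\ref{dim}(2) leave $e^{O(\eps tn)}$ possibilities for $u^-$. Given $u^-$, the second bound and Lemma~\ref{LA} leave $e^{O(\eps tn)}$ possibilities for $w$. Then $u^+$ is determined.

Letting $n\to\infty$ and then $\eps\to0$, we obtain $5\alpha\geq4\delta-1+2\alpha$. Thus $4\delta-1\leq3\alpha\leq3\delta$, which contradicts $\delta>1$.
\end{proof}

Propositions~\ref{lower} and~\ref{upper} together prove Theorem~\ref{main}.

\section{Proofs of Corollaries \ref{pd} and \ref{coarse}}

\begin{proof}[Proof of Corollary \ref{pd}]
Let $H<\Gamma$ be such a group, which we may assume orientable. By Theorem~\ref{main} it contains a regular $\Z^2$. It does not have finite index in $\Gamma$, since the dualizing module $\mathrm{St}$ has infinite rank. By Oh's theorem it is therefore not Zariski-dense. As it contains transvections, it virtually fixes a rational point or line, and we may assume $H<\Z^2\rtimes\SL_2(\Z)$.

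The group $N=H\cap\Z^2$ is nontrivial, because $\SL_2(\Z)$ contains no $\Z^2$. If $N$ has rank one, then $H$ is virtually nilpotent. If $N$ has rank two, then $H/N$ is virtually free, and it is two-ended because $H^3(H;\Z H)\cong\Z$. In both cases $H$ is virtually $\Z^2\rtimes\Z$. Finally, $\Gamma$ contains no $\Z^3$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coarse}]
Let $Z$ be the triangulated universal cover of the manifold, and suppose that $Z$ embeds coarsely in a finitely generated thin subgroup $H$. We may assume that $H$ is torsion-free. The group $\Gamma$ acts properly and cocompactly on a contractible $3$-dimensional complex $W$ \cite{So}. The embedding extends to a cellular map $f\colon Z\to W$ that is uniformly proper, sends simplices to chains of bounded size, and has image in a bounded neighborhood of an $H$-orbit.

Then $f_*[Z]$ is a locally finite $3$-cycle with bounded coefficients. It is nonzero, since the uniform contractibility of $Z$ gives $f$ a proper left homotopy inverse on the subcomplex carrying its image. As $W$ has no $4$-cells, this cycle defines a nonzero class in $H_3(H;\ell^\infty(H))$. This contradicts Theorem~\ref{main} and Oh's theorem.
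\end{proof}

\end{document}
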